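# Sub-ballistic transport and the area law for the Anderson model at every disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Anderson model on $\mathbb Z^d$, in any dimension, with uniformly distributed potential of any positive strength. We prove that the mean square displacement is $O(t^{2-\kappa})$ for some $\kappa>0$. We deduce that the Fermi gas obeys a strict area law for all Rényi entanglement entropies, at every Fermi energy in the spectrum outside a set of Hausdorff dimension less than one. No localization hypothesis is made. We also prove that the Drude weight vanishes for every non-constant i.i.d. potential, which answers a question of Klein and Müller.

## 1. The problems and the results

Let $H=\Delta+V$ on $\ell^2(\mathbb Z^d)$, where $(\Delta f)(x)=\sum_{|y-x|=1}f(y)$ and the $V_x$ are i.i.d. Theorems 1 and 2 use the following assumption.

**(R)** The law of $V_0$ has a density $\rho$ supported on an interval $[a,b]$, with $0<\rho_-\le\rho\le\rho_+<\infty$ there.

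Under (R) the spectrum is almost surely $[E_-,E_+]=[a-2d,b+2d]$.

Define the mean square displacement
$$M(t)=\mathbb E\sum_x|x|^2\,|e^{-itH}(0,x)|^2 .$$
Let $P_E=\mathbf 1_{(-\infty,E]}(H)$ be the Fermi projection. The Rényi entanglement entropy of a finite set $\Lambda$ is
$$S_\alpha(\Lambda,E)=\operatorname{tr}h_\alpha(\mathbf 1_\Lambda P_E\mathbf 1_\Lambda),\qquad h_\alpha(u)=\frac{\log(u^\alpha+(1-u)^\alpha)}{1-\alpha}.$$
The limiting case $\alpha=1$ is the von Neumann entropy. We write $\partial\Lambda$ for the set of edges joining $\Lambda$ to its complement.

### Previous results

**Entanglement.** Without disorder, the entropy of a region of diameter $L$ grows like $L^{d-1}\log L$ [Wo, GK, HLS, LSS]. Potter [Po] predicted, by perturbation theory and numerics, that disorder removes the logarithm even in a metal.

The area law was proved for Fermi energies in the exponentially localized regime by Pastur–Slavin [PSl] and Elgart–Pastur–Shcherbina [EPS]. The 2026 survey [PSh] records that the known proofs rest on quantitative localization, and that an area law under substantially weaker spectral assumptions is open.

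**Transport.** The function $M$ is bounded in $d=1$ and at strong disorder (see [St]). Pure point spectrum implies $M(t)=o(t^2)$ [Si]. By the preprint [O2], this covers $d=2$ with the uniform law. At weak coupling $\lambda$, diffusion is known up to times $\lambda^{-2-c}$ [ESY, BDH].

For $d\ge3$ and weak uniform disorder, the preprint [O1] establishes an interval of absolutely continuous spectrum. In that regime I know of no earlier bound as $t\to\infty$ better than the trivial $M(t)=O(t^2)$.

Klein and Müller [KM, §2] posed as open the question whether any amount of disorder removes the atom of the conductivity measure at zero frequency, the Drude weight. In their notation the question is whether $\mathcal Q_0\dot X_1=0$.

### New results

All three theorems hold for every $d\ge1$.

**Theorem 1.** Under (R) there are $\kappa\in(0,1)$ and $C<\infty$, depending on $d$ and $\rho$, such that
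$$M(t)\le C(1+|t|)^{2-\kappa}\qquad\text{for all }t\in\mathbb R.$$

**Theorem 2.** Under (R) there is a deterministic set $\mathcal N$ of Hausdorff dimension at most $1-\kappa/2$ such that the following holds for all $E\in(E_-,E_+)\setminus\mathcal N$ and all $\alpha>0$.

1. There are constants $0<c_\alpha(E)\le C_\alpha(E)<\infty$ such that, for every finite $\Lambda\subset\mathbb Z^d$,
$$c_\alpha(E)\,|\partial\Lambda|\le\mathbb E\,S_\alpha(\Lambda,E)\le C_\alpha(E)\,|\partial\Lambda| .$$
Moreover $\int_{E_-}^{E_+}C_\alpha(E)\,dE<\infty$.
2. For $\Lambda_L=\{1,\dots,L\}^d$, the limit of $L^{1-d}\,\mathbb E S_\alpha(\Lambda_L,E)$ exists in $(0,\infty)$. If $d\ge2$, then $L^{1-d}S_\alpha(\Lambda_L,E)$ converges to this constant in $L^1(\mathbb P)$.

**Theorem 3.** If the law of $V_0$ is not a point mass, then the Drude weight vanishes and $M(t)=o(t^2)$. No regularity or moment assumption is needed.

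In particular, the area law holds at almost every energy of the delocalized interval of [O1]. Our proofs do not use [O1] or [O2].

We do not obtain the diffusive bound $M(t)=O(t)$, and we do not show that $\mathcal N$ is empty. Exceptional energies do occur in the random dimer model [MPS].

### Method

We start from the key idea of Helling, Leschke and Spitzer [HLS]. They write the particle-number variance as the squared Fermi kernel integrated against the volume that a set loses under translation. To first order this volume is a boundary term, proportional to the length of the translation. In our setting their identity reads
$$\mathbb E\|\mathbf 1_\Lambda f(H)\mathbf 1_{\Lambda^c}\|_{\rm HS}^2=\sum_x|\Lambda\setminus(\Lambda-x)|\;\mathbb E|f(H)(0,x)|^2\le|\partial\Lambda|\,D(f),\tag{1}$$
where
$$D(f)=\sum_x|x|_1\,\mathbb E|f(H)(0,x)|^2 .$$
The equality is stationarity. The inequality follows by splitting $x$ into unit steps.

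For the clean Fermi projection this first moment diverges logarithmically, which is the source of the logarithm in [HLS]. We show that with disorder it converges. A Fourier transform in the Fermi energy reduces this to Theorem 1, and rational approximation then passes from (1) to all entropies.

The mechanism behind Theorem 1 is as follows. Ballistic motion and time reversal force a certain vector to be almost real. Changing one potential value rotates that vector by a random phase.

## 2. Preliminaries

Let $X$ be multiplication by $x_1$, and let $J=[H,X]=[\Delta,X]$. The operator $J$ is real and antisymmetric, with $\|J\|\le2$ and $\|J\delta_0\|^2=2$.

We use the standard calculus of covariant operators [KM]. On bounded, translation covariant random operators, $\tau(K)=\mathbb E K(0,0)$ is a faithful trace. Complete these operators in the norm $(\mathbb E\|K\delta_0\|^2)^{1/2}$. Left and right multiplication by $H$ are commuting self-adjoint operators $H_L,H_R$ on this Hilbert space. Let $\nu$ be their joint spectral measure in the vector $J$.

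We say that $K=\varphi(H_L,H_R)J$ has *symbol* $\varphi$. For example, $f_1(H)Jf_2(H)$ has symbol $f_1(s)f_2(s')$. Then
$$\mathbb E\|K\delta_0\|^2=\int|\varphi(s,s')|^2\,d\nu(s,s').\tag{2}$$

From now on $\lambda=s-s'$, and $\mu$ is the image of $\nu$ under $\lambda$. The Drude weight is $\mu(\{0\})$, which is the squared norm of $\mathcal Q_0\dot X_1$. Duhamel's formula, (2) and cubic symmetry give
$$M(t)=d\int\frac{4\sin^2(\lambda t/2)}{\lambda^2}\,d\mu(\lambda).\tag{3}$$

Let $z=E+i\eta$ with $0<\eta\le1$. Put $R(s)=(s-z)^{-1}$ and $G=R(H)$. Bars and imaginary parts of vectors are taken entrywise. Since $H$ is real, $G^T=G$ and $\bar G=G^*$. The columns of $G$ decay exponentially, and $[X,G]=GJG$. Set
$$g_x=G(x,x),\qquad U_x=XG\delta_x,\qquad w_x=\|(X-x_1)G\delta_x\|^2 .$$
Then $U_0=GJG\delta_0$, $w_0=\|U_0\|^2$ and $\eta\|G\delta_x\|^2=\operatorname{Im}g_x$.

With $\omega=\lambda^2/(\lambda^2+\eta^2)$, define
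$$A(z)=\mathbb Ew_0=\int|R(s)R(s')|^2d\nu,\qquad B(z)=\int\omega\,|R(s)R(s')|^2d\nu,$$
$$\Phi(\eta)=\int\frac{4\eta^2}{\lambda^2+4\eta^2}\,d\mu .$$
We have $\int|R(s)R(s')|^2dE=2\pi/(\eta(\lambda^2+4\eta^2))$ and $\omega\le4\lambda^2/(\lambda^2+4\eta^2)$. Therefore
$$\eta^3\int_{\mathbb R}A\,dE=\frac\pi2\Phi(\eta),\qquad \eta^3\int_{\mathbb R}B\,dE\le\pi\int\frac{8\eta^2\lambda^2}{(\lambda^2+4\eta^2)^2}d\mu=\pi\eta\,\Phi'(\eta).\tag{4}$$

Finally we recall the rank-one formulas. We have $g_x=(V_x-\Sigma_x)^{-1}$, where $\Sigma_x$ does not depend on $V_x$ and $\operatorname{Im}\Sigma_x>0$. Abbreviate $g=g_0$ and $\Sigma=\Sigma_0$. Let $G^\circ$ be the resolvent of the restriction of $H$ to $\mathbb Z^d\setminus\{0\}$, extended by zero, and let $\psi=\delta_0-G^\circ\Delta\delta_0$. Then
$$G=G^\circ+g\,\psi\psi^T,\qquad G\delta_0=g\psi,\qquad U_y=XG^\circ\delta_y+g\,\psi(y)X\psi .\tag{5}$$
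Neither $G^\circ$ nor $\psi$ depends on $V_0$.

We write $\mathbb E_S$ and $\mathbb P_S$ for integration over $(V_x)_{x\in S}$ alone, and $\mathbb E_0$ for $\mathbb E_{\{0\}}$.

## 3. The phase lemma

This section holds for every single-site law.

**Lemma 4.** There is a vector $\Xi$, not depending on $V_0$, such that
$$\|g\Xi\|^2=w_0\qquad\text{and}\qquad\mathbb E\|\operatorname{Im}(g\Xi)\|^2\le20\,B(z).$$

*Proof.* Put $\Xi=(1-2i\eta\bar G^\circ)X\psi$. The operator in parentheses is a Cayley transform and hence unitary. Thus $\|g\Xi\|=\|gX\psi\|=\|U_0\|$.

Let $Y=\bar GJG\delta_0$. Then $Y=\bar G(H-z)U_0=(1-2i\eta\bar G)U_0$. By (5),
$$g\Xi=Y+2i\eta\,m\,\bar\psi,\qquad m=(\bar G\delta_0)^TU_0=\delta_0^TG\bar GJG\delta_0 .\tag{6}$$

*The term $Y$.* Since $J$ is real, $\operatorname{Im}Y$ corresponds to the symbol $\operatorname{Im}(\overline{R(s)}R(s'))$. Its modulus is
$$\eta|\lambda|\,|R(s)R(s')|^2\le\min(1,|\lambda|/\eta)\,|R(s)R(s')|\le\sqrt{2\omega}\,|R(s)R(s')| .$$
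Hence $\mathbb E\|\operatorname{Im}Y\|^2\le2B$.

*The term $m$.* Split $J=J_1+J_2$, where
$$J_1=\frac\eta2\int_{\mathbb R}e^{-\eta|t|}e^{itH}Je^{-itH}dt .$$
The symbols of $J_1$ and $J_2$ are $1-\omega$ and $\omega$. The weight $e^{-\eta|t|}$ is even, so $J_1^T=-J_1$. Transposition therefore gives
$$\delta_0^TG\bar GJ_1G\delta_0=-\delta_0^TGJ_1\bar GG\delta_0 .$$
It follows that $m=(G\delta_0)^TZ$, where
$$Z=\bar GJ_2G\delta_0+\tfrac12(\bar GJ_1-J_1\bar G)G\delta_0 .$$
The symbol corresponding to $Z$ is
$$\overline{R(s)}R(s')\Big[\omega-\tfrac12\lambda(1-\omega)\overline{R(s')}\Big].$$
Since $|R|\le1/\eta$, the bracket has modulus at most $\frac32\sqrt\omega$. Thus $\mathbb E\|Z\|^2\le\frac94B$.

Finally, $\eta\|\psi\|\,\|G\delta_0\|=\operatorname{Im}g/|g|\le1$. So (6) gives $\|\operatorname{Im}(g\Xi)\|\le\|\operatorname{Im}Y\|+2\|Z\|$. The lemma follows because $(\sqrt2+3)^2<20$. ∎

## 4. The phase is random on a fixed fraction of the weight

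Assume (R). This section proves the following estimate.

**Proposition 5.** Let $I\subset(E_-,E_+)$ be compact. For $E\in I$ and $0<\eta\le1$,
$$A(z)\le C\big(B(z)+\eta^{-1}\big).$$

Constants in this section may depend on $d,\rho,I$, but never on $z$. Let
$$\theta_x=\int_a^b\frac{\operatorname{Im}\Sigma_x}{|v-\Sigma_x|^2}\,dv\in(0,\pi)$$
be the angle under which $[a,b]$ is seen from $\Sigma_x$. Define
$$\Gamma=\mathbb E[\theta_0^2w_0],\qquad A_*=A+\eta^{-1},\qquad\Gamma_*=\Gamma+\eta^{-1}.$$
Since $\mathbb E_0\operatorname{Im}g\le\rho_+\theta_0$, we have $\mathbb E\|G\delta_x\|^2\le\pi\rho_+/\eta$. Stationarity then gives
$$\mathbb E\|U_x\|^2\le C_xA_*,\qquad\mathbb E\big[\theta_x^2\|U_x\|^2\big]\le C_x\Gamma_* .\tag{7}$$

We also use the resolvent identity in the following form. If $V'$ agrees with $V$ outside a finite set $S$, then
$$U_0(V)=U_0(V')+\sum_{y\in S}(V_y'-V_y)\,G(y,0)\,U_y(V'),\tag{8}$$
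where $G$ is evaluated at $V$.

**Lemma 6.** $\Gamma\le CB$.

*Proof.* As $V_0=v$ runs through $[a,b]$, the angle $\phi=\arg g$ runs through an interval of length $\theta_0$, and $|d\phi|=\operatorname{Im}\Sigma\,|g|^2dv$. On such an interval, for any $\zeta\in\mathbb C$,
$$\int\big(\operatorname{Im}(e^{i\phi}\zeta)\big)^2d\phi\ge\tfrac12(\theta_0-\sin\theta_0)|\zeta|^2\ge c\,\theta_0^3|\zeta|^2 .$$
Summing over the entries of $\Xi$ gives
$$\mathbb E_0\|\operatorname{Im}(g\Xi)\|^2\ge c\rho_-\frac{\theta_0^3\|\Xi\|^2}{\operatorname{Im}\Sigma}.$$
The same change of variables gives $\mathbb E_0w_0\le\rho_+\theta_0\|\Xi\|^2/\operatorname{Im}\Sigma$. Now apply Lemma 4. ∎

It remains to prove $A\le C\Gamma_*$. In other words, the weight $w_0$ must not concentrate where $\theta_0$ is small.

### 4.1 The angle is large with positive conditional probability

The next lemma is a conditional, one-site version of the lower bound on the density of states [We, HM].

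**Lemma 7.** There are a box $Q=[-\ell,\ell]^d\cap\mathbb Z^d$ and $c_1>0$ such that $\mathbb P_Q(\theta_0\ge c_1)\ge c_1$ for all $E\in I$, all $0<\eta\le1$, and every potential outside $Q$.

*Proof.* Since $\mathbb E_0\operatorname{Im}g\le\rho_+\theta_0$ and $\theta_0\le\pi$, it suffices to show $\mathbb E_Q\operatorname{Im}g\ge c$.

Choose $s>0$ such that each $E\in I$ admits $t_0\in[a+2s,b-2s]$ with $|E-t_0|\le2d-s$. The density of states of $\Delta$ is a $d$-fold convolution of arcsine laws, so it is bounded below on compact subsets of $(-2d,2d)$. Hence there is $c_2>0$ such that
$$G_{\rm f}=(\Delta+t_0-i\gamma-z)^{-1}\quad\text{satisfies}\quad\operatorname{Im}G_{\rm f}(0,0)\ge c_2\qquad(0<\gamma\le1).$$
Fix $\gamma\in(0,1]$ with $\gamma/s^2\le c_2/4$.

In $Q$ write $V_x=t+\xi_x$, where $\xi_0=0$ and $|\xi_x|\le\varepsilon\le s$. By the Schur complement formula, the compression of $G$ to $Q$ is $(t-K)^{-1}$, where $K$ does not depend on $t$ and $(K-K^*)/2i\ge\eta$.

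Let $f(t)=(t-K)^{-1}(0,0)$. In the closed lower half-plane, $f$ is bounded and analytic with positive imaginary part. Also $f(t)=1/t+O(|t|^{-2})$, so $\int_{\mathbb R}\operatorname{Im}f=\pi$. Poisson's formula yields
$$\operatorname{Im}f(t_0-i\gamma)\le\frac1{\pi\gamma}\int_{|t-t_0|\le s}\operatorname{Im}f(t)\,dt+\frac\gamma{s^2}.\tag{9}$$

Let $\varphi=(t_0-i\gamma-K)^{-1}\delta_0$, so that $\|\varphi\|\le1/\gamma$. Let $\chi(x)=(1-|x|_\infty/\ell)_+$. The exterior affects $K$ only at sites with $|x|_\infty=\ell$, where $\chi=0$. Thus
$$(\Delta+t_0-i\gamma-z)\chi\varphi=\delta_0-\xi\chi\varphi+[\Delta,\chi]\varphi .$$
Applying $G_{\rm f}$ and evaluating at $0$ gives
$$|f(t_0-i\gamma)-G_{\rm f}(0,0)|\le\gamma^{-2}(\varepsilon+2d/\ell).$$
Fix $\varepsilon$ and $\ell$ so that the right side is at most $c_2/4$. The integral in (9) is then at least $\pi\gamma c_2/2$.

The map $(t,\xi)\mapsto(V_x)_{x\in Q}$ has Jacobian one, and the potentials with $|t-t_0|\le s$ take values in $[a,b]$. Hence
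$$\mathbb E_Q\operatorname{Im}g\ge\rho_-^{|Q|}(2\varepsilon)^{|Q|-1}\pi\gamma c_2/2 .\qquad∎$$

Fix this box $Q$.

**Lemma 8.** There is a random variable $w_*\ge0$, depending only on the potential outside $Q$, with the following properties. First, $\mathbb Ew_*\le C\Gamma$. Second, for each $\varepsilon>0$ there is a deterministic $C_\varepsilon$ such that $\mathbb P_Q(w_0>C_\varepsilon w_*)\le\varepsilon$.

*Proof.* Let $G_*$ be the resolvent with the potential set to zero in $Q$. Then $G\delta_0=G_*(1+V\mathbf 1_QG_*)^{-1}\delta_0$, and the inverse can be computed in $\ell^2(Q)$. By Cramer's rule, $w_0=p/q$, where $p\ge0$ and $q>0$ are real polynomials in $(V_x)_{x\in Q}$ of degree at most $2|Q|$. Put $w_*=\sup p/\sup q$, with suprema over $[a,b]^Q$.

Polynomials of this degree with supremum norm one form a compact set, and each has a null zero set. So the measure of the set where such a polynomial has modulus at most $u$ tends to zero uniformly as $u\to0$. Applying this to $p$ and $q$ gives
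$$\mathbb P_Q\big(C_\varepsilon^{-1}w_*\le w_0\le C_\varepsilon w_*\big)\ge1-\varepsilon .$$
Taking $\varepsilon=c_1/2$ and using Lemma 7, we get $\mathbb E_Q[\theta_0^2w_0]\ge c\,w_*$. ∎

### 4.2 Resonant configurations

Let $r=\operatorname{dist}(\Sigma,[a,b])>0$. This does not depend on $V_0$, and $|g|\le1/r$.

**Lemma 9.** There is $r_0>0$ such that $\mathbb E[w_0;\,r\le r_0]\le\frac14A_*+C\Gamma_*$.

*Proof.* We have $\psi(0)=1$ and $(H-z)\psi=0$ away from the origin. Evaluate this equation at $\pm(1,0,\dots,0)$. Since $V-z$ is bounded, we find two sites $y_+,y_-$, with positive and negative first coordinate respectively, such that
$$|y_\pm|_1\le2,\qquad|\psi(y_\pm)|\ge c_0>0 .$$
Choose them by a fixed rule from $\psi$, so that they do not depend on $V_0$. Put $S=\{0,y_+,y_-\}$.

Suppose $r\le r_0\le b-a$. Let $\mathcal J\subset[a,b]$ be an interval of length $r$ containing the point $v_*$ of $[a,b]$ nearest to $\Sigma$. For $v,v'\in\mathcal J$,
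$$|g(v)|\ge\frac1{2r},\qquad|g(v)-g(v')|\ge\frac{|v-v'|}{4r^2}.$$
Hence, for any vectors $p$ and $q\ne0$, the set
$$\{v\in\mathcal J:\|p+g(v)q\|\le\|q\|/(64r)\}$$
has diameter at most $r/8$.

By (5), each of the four quantities $U_{y_\pm}$, $g_{y_\pm}$ has the form $p+gq$. Remove the four corresponding sets from $\mathcal J$. This leaves a set $\mathcal J'$ of measure at least $r/2$ such that, for $V_0\in\mathcal J'$,
$$\|U_y\|\ge\tfrac1{64}|\psi(y)|\,\|U_0\|,\qquad|V_y-\Sigma_y|\le C_0r\qquad(y\in S).\tag{10}$$

On $[a,b]$ we have $|v-\Sigma|^2\ge r^2+(v-v_*)^2$. Thus
$$\mathbb E_0w_0\le\frac{\pi\rho_+}r\|X\psi\|^2,\qquad\mathbb E_0[w_0;V_0\in\mathcal J']\ge\frac{\rho_-}{8r}\|X\psi\|^2 .$$
Up to a fixed factor, it therefore suffices to bound the expectation of $w_0$ on the event $\{r\le r_0,\ V_0\in\mathcal J'\}$. Require $C_0r_0\le(b-a)/2$, let $K\ge1$, and split this event into three cases.

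*(a) For some $y\in S$, $V_y$ is at distance at least $C_0r$ from $\{a,b\}$.* By (10), $\operatorname{Re}\Sigma_y\in[a,b]$ and $\operatorname{Im}\Sigma_y\le(b-a)/2$. So $\theta_y\ge\pi/4$, and $w_0\le C\theta_y^2\|U_y\|^2$. By (7), this case contributes at most $C\Gamma_*$.

*(b) For some $y\in S$, $|\psi(y)|>K$.* Then $w_0\le CK^{-2}\|U_y\|^2$. This case contributes at most $CK^{-2}A_*$.

*(c) Neither (a) nor (b) holds.* Let $d_S$ be the distance from $(V_y)_{y\in S}$ to the set of corners of $[a,b]^3$. Then $d_S\le\sqrt3C_0r$, and $|G(y,0)|\le K/r\le CK/d_S$ for $y\in S$. Square (8) and average over $(V'_y)_{y\in S}$. In case (c) this gives
$$w_0\le CK^2\,d_S^{-2}\,\mathbf 1_{\{d_S\le Cr_0\}}\sum_{y\in S}\mathbb E_S\|U_y\|^2 .$$
Bound the right side by its sum over the finitely many possible deterministic triples $S$. For each triple the last factor does not depend on $(V_y)_{y\in S}$. Since there are three variables,
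$$\mathbb E[d_S^{-2};\,d_S\le Cr_0]\le Cr_0 .$$
So this case contributes at most $CK^2r_0A_*$.

The constants do not depend on $K$ or $r_0$. Choose first $K$ large and then $r_0$ small. ∎

### 4.3 Proof of Proposition 5

Fix $r_0$ from Lemma 9. If $r>r_0$, then $|v-\Sigma|\le Cr$ on $[a,b]$. The variance of $g$ under $\mathbb E_0$ is therefore at least $cr^{-4}$. By (5), for every value of $V_0$,
$$\mathbb E_0\|U_y\|^2\ge cr^{-4}|\psi(y)|^2\|X\psi\|^2\ge c\,|G(y,0)|^2w_0 .$$
Let $\mathcal F=\{\max_{y\in Q}|G(y,0)|\le K_1\}$. By (7), for $K_1$ large enough,
$$\mathbb E[w_0;\ r>r_0,\ \mathcal F^c]\le CK_1^{-2}A_*\le\tfrac14A_* .\tag{11}$$

To treat $\mathcal F$, fix the potential outside $Q$ and divide $[a,b]^Q$ into cubical cells of side $(b-a)/N$. Each cell has probability at least $(\rho_-(b-a)/N)^{|Q|}$. By Lemma 8, the inequality $w_0\le C_Nw_*$ holds on at least half of the probability of each cell.

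If $V\in\mathcal F$ and $V'$ lie in the same cell $\mathcal C$, then (8) gives
$$w_0(V)\le2w_0(V')+CK_1^2N^{-2}\sum_{y\in Q}\|U_y(V')\|^2 .$$
Average $V'$ over the part of $\mathcal C$ where $w_0\le C_Nw_*$. We obtain
$$w_0(V)\le2C_Nw_*+2CK_1^2N^{-2}\sum_{y\in Q}\mathbb E_Q\big[\|U_y\|^2\,\big|\,\mathcal C\big].$$
Take expectations, use (7) and Lemma 8, and choose $N$ large. Then
$$\mathbb E[w_0;\mathcal F]\le C\Gamma+\tfrac14A_* .\tag{12}$$

Lemma 9, (11) and (12) give $A\le\frac34A_*+C\Gamma_*$. Since $A$ is finite, $A\le C\Gamma_*$. Lemma 6 completes the proof. ∎

## 5. Proof of Theorem 1

Near $E_\pm$ we use the following known theorem, which holds at every disorder strength.

> **Band edge estimate** [St, §7]. Suppose the single-site density is bounded and compactly supported. There are $s\in(0,1)$ and $\varepsilon_0,c,C>0$ such that $\mathbb E|G(0,x)|^s\le Ce^{-c|x|}$ for all $x$, all $\eta>0$ and all $E\in[E_-,E_-+\varepsilon_0]$.

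The same holds on $[E_+-\varepsilon_0,E_+]$. To see this, replace $V$ by $-V$ and conjugate with $(-1)^{|x|_1}$.

Since $|G(0,x)|\le1/\eta$, we get $A(z)\le C\eta^{-2}$ on both intervals. For $E<E_-$, the spectral formula for $A$ gives
$$A(E+i\eta)\le\min\{A(E_-+i\eta),\ 2|E-E_-|^{-4}\},$$
and similarly for $E>E_+$. On the remaining compact set of energies we apply Proposition 5. Altogether,
$$\int A\,dE\le C\int B\,dE+C\eta^{-2}.$$

By (4), and since $\Phi'\ge0$, there is $\kappa\in(0,\frac12]$ such that
$$\kappa\,\Phi(\eta)\le\eta\,\Phi'(\eta)+C\eta\qquad(0<\eta\le1).$$
Thus $(\eta^{-\kappa}\Phi)'\ge-C\eta^{-\kappa}$. Integrating from $\eta$ to $1$ yields $\Phi(\eta)\le C\eta^\kappa$.

For $|t|\ge1$, formula (3) gives
$$M(t)\le2d\,t^2\,\Phi(1/|t|)\le C|t|^{2-\kappa}.$$
For $|t|\le1$ it gives $M(t)\le2d$. ∎

## 6. Proof of Theorem 2

Put $\chi=\mathbf 1_\Lambda$ and $T=\chi P_E(1-\chi)$. Let $s_1\ge s_2\ge\dots$ be the singular values of $T$. Since $TT^*=\chi P_E\chi-(\chi P_E\chi)^2$,
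$$S_\alpha(\Lambda,E)=\sum_j\varphi_\alpha(s_j^2),\qquad\text{where }\varphi_\alpha(u(1-u))=h_\alpha(u).\tag{13}$$
The function $\varphi_\alpha$ is continuous on $[0,\frac14]$ and satisfies $\varphi_\alpha(u)\ge cu$. For $0<p<\min(\alpha,1)$ it is $o(u^p)$ as $u\to0$.

Since $\mathbb E\operatorname{Im}g\le\pi\rho_+$, any fixed real number is almost surely not an eigenvalue of $H$.

### 6.1 Rational approximation of the step function

We use a variant of Newman's construction [Ne]. The use of rational approximation to bound singular values is familiar from numerical linear algebra [BT].

For $m\ge0$ let
$$q_m(u)=\prod_{k=0}^m(2^{-k}+u)^{2m},\qquad r_m(u)=\frac{q_m(-u)}{q_m(u)+q_m(-u)}.$$
The function $r_m$ has degree at most $n_m=2m(m+1)$. It has no real poles, and $0\le r_m\le1$ on $\mathbb R$. A non-constant rational function of degree $n$ takes each value at most $n$ times, so the total variation of $r_m$ is at most $n_m$.

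For $2^{-m}\le u\le1$, all the ratios $|2^{-k}-u|/(2^{-k}+u)$ are at most $1$, and one of them is at most $\frac13$. Hence $r_m(u)=1-r_m(-u)\le9^{-m}$ there.

Let $W=E_+-E_-$ and define the error
$$e_m(u)=\big(\mathbf 1_{u\le0}-r_m(u/W)\big)\mathbf 1_{|u|\le W}.$$
For $E\in(E_-,E_+)$,
$$P_E=r_m\big((H-E)/W\big)+e_m(H-E).\tag{14}$$
The $L^1$ norm and the total variation of $e_m$ give
$$|\hat e_m(t)|\le C\min\{2^{-m},\ (m+1)^2/|t|\}.\tag{15}$$

Set $D_m(E)=D(e_m(\cdot-E))$. Let $\mathcal N$ be the set of $E\in(E_-,E_+)$ for which
$$K_p(E)=\sum_{m\ge0}(m+1)^2D_m(E)^p$$
is infinite for some $p\in(0,1)$. Rational $p$ suffice, so $\mathcal N$ is a Borel set.

**Lemma 10.** We have $\dim_H\mathcal N\le1-\kappa/2$, and each $K_p$ is Lebesgue integrable on $(E_-,E_+)$.

*Proof.* Let $1-\kappa/2<\gamma\le1$. Let $\sigma$ be a measure on $(E_-,E_+)$ that gives mass at most $l^\gamma$ to every interval of length $l$. Choose $\beta$ with $1-\gamma<\beta<\kappa/2$.

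Every bounded, continuous, square integrable function $F$ with values in a Hilbert space satisfies
$$\int\|F\|^2d\sigma\le C\int(1+|t|)^\beta\|\hat F(t)\|^2dt .\tag{16}$$
Indeed, take a smooth dyadic decomposition $F=\sum_{k\ge0}F_k$ in the Fourier variable. It converges pointwise. Each piece satisfies $F_k=F_k*2^k\phi(2^k\cdot)$ for a fixed Schwartz function $\phi$. By Cauchy–Schwarz and the hypothesis on $\sigma$,
$$\int\|F_k\|^2d\sigma\le C2^{k(1-\gamma)}\|F_k\|_{L^2}^2 .$$
Summing square roots and using $\beta>1-\gamma$ proves (16).

Apply (16) to $F(E)=e_m(H-E)(0,x)$, with values in $L^2(\mathbb P)$. This function is continuous, because $e_m$ has finitely many jumps and fixed energies are almost surely not eigenvalues. By the spectral theorem,
$$\hat F(t)=\hat e_m(-t)\,e^{-itH}(0,x).$$
Theorem 1 and Cauchy–Schwarz give
$$\sum_x|x|_1\,\mathbb E|e^{-itH}(0,x)|^2\le C(1+|t|)^{1-\kappa/2}.$$
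Put $\kappa'=\kappa/2-\beta>0$. Using (15) and splitting the integral at $|t|=2^m$, we get
$$\int D_m\,d\sigma\le C\int|\hat e_m(t)|^2(1+|t|)^{1-\kappa'}dt\le C(m+1)^4\,2^{-\kappa'm}.$$

By Hölder's inequality $\int K_p\,d\sigma<\infty$ for all $p\in(0,1)$. In particular $\sigma(\mathcal N)=0$. Frostman's lemma now gives the dimension bound. Lebesgue measure is the case $\gamma=1$. ∎

### 6.2 The upper bound

The commutator $[H,\chi]$ has rank at most $2|\partial\Lambda|$. For non-real $\zeta$, the range of $[(H-\zeta)^{-k},\chi]$ lies in
$$\sum_{j=1}^k(H-\zeta)^{-j}\operatorname{Ran}[H,\chi].$$
By partial fractions, $\chi\,r_m((H-E)/W)(1-\chi)$ therefore has rank at most $N_m=2n_m|\partial\Lambda|$. Note that $N_0=0$.

By (14), the Eckart–Young theorem and (1),
$$\mathbb E\sum_{j>N_m}s_j^2\le\mathbb E\|\chi\,e_m(H-E)(1-\chi)\|_{\rm HS}^2\le|\partial\Lambda|\,D_m(E).$$
Apply Hölder's inequality on each block $N_m<j\le N_{m+1}$. For $0<p<1$ this gives
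$$\mathbb E\sum_js_j^{2p}\le\sum_{m\ge0}N_{m+1}^{1-p}\big(|\partial\Lambda|D_m(E)\big)^p\le C\,K_p(E)\,|\partial\Lambda| .\tag{17}$$
Together with (13) and Lemma 10, this proves the upper bound and the integrability of $C_\alpha$.

### 6.3 The lower bound

Write $P=P_E$, and let $y$ be a neighbor of $0$. By (13), the equality in (1), and cubic symmetry,
$$\mathbb ES_\alpha(\Lambda,E)\ge c\,|\partial\Lambda|\;\mathbb E|P(0,y)|^2 .$$
Suppose the last expectation vanishes. Then $\tau(\Delta P)=0$. Let $P'$ be the diagonal part of $P$, so that $0\le P'\le1$. We get
$$0=\tau\big((H-E)(P'-P)\big)=\tau\big(|H-E|(1-P)P'\big)+\tau\big(|H-E|P(1-P')\big).$$
Each term on the right is the trace of a product of two positive operators. So both products vanish.

Since $E$ is almost surely not an eigenvalue, it follows that $(1-P)P'=0$ and $P(1-P')=0$. Hence $P=P'$. A diagonal operator commuting with $H$ is a multiple of the identity, so $P$ is $0$ or $1$. This is impossible for $E\in(E_-,E_+)$.

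### 6.4 The limit for cubes

Fix $E\notin\mathcal N$ and take $\Lambda=\Lambda_L$. We make two approximations. Each changes $L^{1-d}S_\alpha$ by an arbitrarily small amount in $L^1(\mathbb P)$, uniformly in $L$.

*First approximation.* Fix $0<p<\min(\alpha,1)$. For every $\varepsilon>0$ there is a polynomial $q$ with $q(0)=0$ and $|\varphi_\alpha(u)-q(u)|\le\varepsilon u^p$ on $[0,\frac14]$. To find it, cut $\varphi_\alpha$ off near $0$ and approximate the quotient by $u$ uniformly. By (17), it suffices to treat $\operatorname{tr}(TT^*)^k$ for each $k\ge1$.

*Second approximation.* The functional $D^{1/2}$ is a seminorm, and $D_m(E)\to0$. Each function $r_m((\cdot-E)/W)$ is analytic near $[E_-,E_+]$. It therefore has polynomial approximants on that interval whose errors are exponentially small in the degree. For a polynomial $f$ we have
$$D(f)\le(\deg f)\sup_{[E_-,E_+]}|f|^2 ,$$
so these approximants also converge in $D^{1/2}$.

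Consequently there is a polynomial $f$ with $\|f(H)\|\le2$ and $D(\mathbf 1_{(-\infty,E]}-f)<\varepsilon^2$. Put $T'=\chi f(H)(1-\chi)$. Telescoping, Cauchy–Schwarz and (1) give
$$\mathbb E\big|\operatorname{tr}(TT^*)^k-\operatorname{tr}(T'T'^*)^k\big|\le C_k\,\mathbb E\big[\|T-T'\|_{\rm HS}(\|T\|_{\rm HS}+\|T'\|_{\rm HS})\big]\le C\varepsilon L^{d-1}.$$

*The polynomial case.* The diagonal entries $(T'T'^*)^k(x,x)$ are bounded and vanish outside a boundary layer of fixed width. Each depends only on $V$ and $\chi$ within a fixed distance of $x$. Apart from $O(L^{d-2})$ sites close to two faces, its law depends only on the distance from $x$ to the nearest face.

Hence $L^{1-d}\operatorname{tr}(T'T'^*)^k$ has a convergent mean and variance $O(L^{1-d})$. This proves the convergence in part 2. The limit is positive and finite by part 1. ∎

## 7. Proof of Theorem 3

Now let the law of $V_0$ be arbitrary, but not a point mass. By (3) and (4),
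$$\lim_{t\to\infty}\frac{M(t)}{d\,t^2}=\mu(\{0\})=\frac2\pi\lim_{\eta\to0}\eta^3\int A\,dE .$$
We show that the last limit is zero. Since $U_0=GJG\delta_0$ and $X^2G\delta_0=2GJGJG\delta_0+G[X,J]G\delta_0$, we have
$$\eta^3w_0\le4\operatorname{Im}g,\qquad\eta^5\|X^2G\delta_0\|^2\le100\operatorname{Im}g .\tag{18}$$
Recall also that $\int\operatorname{Im}g\,dE=\pi$. Fix $E_0>0$.

**Step 1: $\eta^3w_0\to0$ in measure with respect to $dE\times\mathbb P$ on $|E|\le E_0$.**

For $\operatorname{Im}\Sigma>0$, distinct real $v$ give distinct values of $\arg(v-\Sigma)$ modulo $\pi$. So the real quadratic form
$$\zeta\mapsto\mathbb E_0\Big(\operatorname{Im}\frac\zeta{V_0-\Sigma}\Big)^2$$
on $\mathbb C$ is positive definite. It depends continuously on $\Sigma$.

Thus, if $\mathcal K$ is a compact subset of the open upper half-plane, Lemma 4 gives $\mathbb E[w_0;\Sigma\in\mathcal K]\le C_{\mathcal K}B$. By (4) and dominated convergence, $\eta^3\int B\,dE\to0$. Hence
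$$\eta^3\int\mathbb E[w_0;\Sigma\in\mathcal K]\,dE\to0 .\tag{19}$$

By Fatou's theorem on boundary values, $\sup_{0<\eta\le1}|g|$ is finite for almost every $(E,V)$. So, outside a set of arbitrarily small measure, $|V_0|$ and $|g|$ are bounded uniformly in $\eta$.

On the remaining set, $\eta^3w_0>\varepsilon$ implies $\operatorname{Im}g>\varepsilon/4$ by (18). This confines $\Sigma=V_0-1/g$ to a compact subset of the open upper half-plane. Now (19) proves Step 1.

By cubic symmetry, the same conclusion holds for $\eta^3W_0$, where $W_x=\sum_y|y-x|^2|G(x,y)|^2$.

**Step 2: no mass travels a ballistic distance.**

Let $T$ be a contraction that is a finite sum of rank-one operators $T_j$. We use the following inequality of Rotfel'd type:
$$\|T\|_{\rm HS}^2\le\sum_j\min(1,\|T_j\|).\tag{20}$$
To prove it, let $\Pi$ project onto the span of the ranges of those $T_j$ with $\|T_j\|>1$. Then $\|\Pi T\|_{\rm HS}^2\le\operatorname{rank}\Pi$. Also $\|(1-\Pi)T\|_{\rm HS}^2$ is at most the trace norm of $(1-\Pi)T$, which is at most the sum of the remaining $\|T_j\|$.

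Fix $\varepsilon>0$ and put $n=\lceil\varepsilon/\eta\rceil$. Let $\chi_k$ be the indicator of $[-kn,kn]^d$. Consider the contraction
$$T=\eta\chi_1G(1-\chi_3)=\eta\chi_1G[H,\chi_2]G(1-\chi_3).$$
It is a sum of $O(n^{d-1})$ rank-one operators, indexed by the oriented boundary edges $(x,y)$ of the middle box. Their norms are at most
$$\eta n^{-2}\sqrt{W_xW_y}\le\varepsilon^{-2}\eta^3\max(W_x,W_y).$$

Put $p(z)=\eta\sum_{|x|_\infty>4n}\mathbb E|G(0,x)|^2$. By stationarity, $\mathbb E\|T\|_{\rm HS}^2\ge\eta n^dp(z)$. So (20) gives
$$p(z)\le C\varepsilon^{-1}\,\mathbb E\min(1,\varepsilon^{-2}\eta^3W_0).$$
By Step 1, $\int_{-E_0}^{E_0}p\,dE\to0$ as $\eta\to0$.

**Step 3: conclusion.**

Split the sum $A=\sum_xx_1^2\,\mathbb E|G(0,x)|^2$ at $|x|_\infty=4n$. Cauchy–Schwarz and (18) give
$$\eta^3A\le16(n\eta)^2\,\mathbb E\operatorname{Im}g+10\sqrt{p\;\mathbb E\operatorname{Im}g}.$$
Use this bound for $|E|\le E_0$, and $\eta^3A\le4\mathbb E\operatorname{Im}g$ elsewhere. We obtain
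$$\frac\pi2\,\mu(\{0\})\le16\pi\varepsilon^2+4\pi\,\mathbb E\|\mathbf 1_{\{|H|\ge E_0\}}\delta_0\|^2 .$$
Let $\varepsilon\to0$ and $E_0\to\infty$. ∎
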